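\documentclass[12pt]{article}
\usepackage{latexsym,amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cS}{{\cal S}}
\newcommand{\eps}{\epsilon}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\bsquare}{\hfill\rule{6pt}{6pt}\medskip}

\begin{document}

\title{Entropy factorization and non-local stochastic quantization of the $\Phi^4_2$ and $\Phi^4_3$ fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An entropy factorization (Shearer) inequality is proved for the continuum, infinite volume $\Phi^4_d$ measures, $d=2,3$, at every coupling and mass for which the susceptibility is finite. It holds for all weighted coverings of $\R^d$ that overlap on a scale $r\le1$, with a constant of the optimal order $r^{-2}$.
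Strictly quasi-regular non-local Dirichlet forms of order $0<\alpha<2$ are then defined by resampling the field in balls. The associated Hunt processes are shown to have a spectral gap, and to relax exponentially fast in entropy, if and only if the susceptibility is finite.
The same inequality extends Nelson's hypercontractive estimate from the free field to these interacting fields, for arbitrary separated regions. A mass gap and a logarithmic Sobolev inequality for the $\Phi^4_3$ Hamiltonian follow in the whole phase of finite susceptibility.

\medskip\noindent
{\bf Key words.} Non-local Dirichlet forms, stochastic quantization, Euclidean $\Phi^4_3$ field, entropy factorization, hypercontractivity
\end{abstract}

\section{Introduction}

We consider the Euclidean $\Phi^4_d$ measures $\nu$ on $\cS'(\R^d)$, $d=2,3$, with no cut-off and with arbitrary coupling and mass. For each $0<\alpha<2$ we define an explicit non-local Dirichlet form on $L^2(\nu)$. Its jumps replace the field inside a ball by a sample from its conditional law given the field outside. We prove that the associated Hunt process converges exponentially fast to equilibrium exactly when $\nu$ has finite susceptibility.

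The main step is an inequality for the measure itself. Let $\Ent_Df$ be the mean conditional entropy of $f$ given the field outside $D$. A special case of Theorem \ref{T1} is
\begin{equation}\label{balls}
\gamma\,\Ent f\ \le\ \frac1{r^{d+2}}\int_{\R^d}\Ent_{B(x,r)}f\,dx,\qquad 0<r\le1,
\end{equation}
for bounded local $f\ge0$, with $\gamma>0$ independent of $r$.

Our starting point is the paper [AKYY 2021] of Albeverio, Kagawa, Yahagi and Yoshida, continued in [AKKYY 2021]. It proposes to quantize Euclidean fields by jump processes whose Dirichlet forms are built from conditional laws of the field measure, and it constructs such forms for the weakly coupled $\Phi^4_d$ fields. Two problems remain open there.

1)\quad The jumps change one coordinate $\phi(\varphi_i)$, with $\varphi_i$ a smooth function, and leave all others fixed. The measure is shown to be invariant, but no lower bound on the form is given. For $d=3$ it is not even evident that the process moves: Hairer has shown that the $\Phi^4_3$ measure on the torus is not quasi-invariant under smooth shifts (cf.\ Appendix B.1 of [Abouzaid et al.\ 2026]). One wants a jump process which actually produces $\nu$ as $t\to\infty$.

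2)\quad Section 6 of [AKYY 2021] asks for the contractivity properties of non-local forms attached to random fields, such as spectral gaps and inequalities of logarithmic Sobolev type.

We solve 1) and 2) by conditioning on regions of space instead of coordinates, under a condition that is necessary and sufficient. The logarithmic Sobolev inequality is obtained in the modified form that is usual for jump processes.

Let us review the related work. Stochastic quantization by diffusions was obtained for $d=2$ in [Albeverio,R\"ockner 91] and on the three-dimensional torus in [Hairer 2014]. For the corresponding forms and generators see [Zhu,Zhu 2018] and [Nagoji 2026]. On $\R^3$, exponential ergodicity of the diffusion at small coupling is proved in [DHYZ 2025]. Jump processes can be derived from such diffusions by subordination [Albeverio,R\"udiger 2003], but then each jump changes the field everywhere in space. Jump updates for lattice fields are studied in [Rothkopf 2026].

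The closest result to ours is [Bauerschmidt,Dagallier 2024]. It proves the logarithmic Sobolev inequality for the {\it gradient} form of the lattice regularized measures, uniformly in the cut-offs, if their susceptibilities are bounded. We take from it the idea of combining the correlation inequality of [Ding,Song,Sun 2023] with the estimates of [Brydges,Fr\"ohlich,Sokal 83b]. Inequality \eqref{balls} is a counterpart of that theorem at every positive scale, the gradient form corresponding formally to $r\to0$. Its right hand side is finite for every bounded local $f$, however irregular.

On a fixed lattice, entropy factorization is known under strong spatial mixing ([Cesi 2001], [Caputo,Parisi 2021]), for Ising type systems at high temperature ([Caputo,Chen,Parisi 2025], by stochastic localization), and for Gaussian free fields [Caputo,Salez 2024]. These results do not give constants that survive the continuum limit of $\Phi^4_d$, in which the single site potential becomes infinitely non-convex. As far as we know, no such inequality has been proved for an interacting continuum field with $d\ge2$. Hypercontractivity between separated regions is classical for the free field ([Nelson 73], [Guerra,Rosen,Simon 75]), and its infinitesimal form is the inequality of [Gross 75]. The mass gap of $\Phi^4_3$ at weak coupling goes back to [Feldman,Osterwalder 76] and [Magnen,S\'en\'eor 76]; see [DHYZ 2025] and [Duch,Gubinelli 2026] for recent approaches to weakly coupled models.

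The paper is organized as follows. Section 2 defines the measures and states the factorization inequality, Theorem \ref{T1}.

Section 3 contains its proof. We observe the lattice field through Gaussian noise, with a precision $\sigma(x)$ that depends on the site. For constant $\sigma$ this is the stochastic localization of [Eldan 2013] and [Chen,Eldan 2022]; for a related argument in the Gaussian case see [Lehec 2014]. The observation adds $\sigma$ to the squared mass. The entropy it reveals is almost supermodular in $\sigma$, with a defect controlled by the two-point function alone (Lemma \ref{L4}). We let $\sigma$ tend to infinity on two separated sets, along profiles that screen each set by layers of increasing mass. The total defect is then small uniformly in the lattice spacing and the volume (Lemma \ref{L5}). In this way no estimate on fields with rough boundary conditions is needed.

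In section 4 we define the non-local forms and prove their closability and strict quasi-regularity (Theorem \ref{T2}). Section 5 gives the convergence of the Hunt processes (Theorem \ref{T3}), the hypercontractive estimate (Theorem \ref{T4}) and its consequences for the Hamiltonian (Theorem \ref{T5}). Section 6 lists some remaining questions.

\section{The $\Phi^4_d$ measures and the factorization of entropy}

Fix $d\in\{2,3\}$ and $\lambda>0$. For $0<\eps\le1$ let $L_\eps=(\eps\Z)^d$. On subsets of $L_\eps$ we write $\int dx$ for $\eps^d\sum_x$. Kernels, $L^p$ norms and the operator norm $\|\cdot\|$ on $L^2$ refer to this measure. We denote indicator functions by $I_A$ and put $\delta_y=\eps^{-d}I_{\{y\}}$. Let $\Delta_\eps$ be the nearest neighbour Laplacian, $G_m(x-y)$ the kernel of $(-\Delta_\eps+m^2)^{-1}$ on $L_\eps$, and
$$\kappa_\eps(m)=-3\lambda G_m(0)+6\lambda^2\int G_m(x)^3dx$$
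the usual counterterm. (For $d=2$ its second term is bounded and could be omitted.) The bare masses $a_\eps$ are any real numbers with
$$|a_\eps-\kappa_\eps(1)|\le b$$
for a constant $b<\infty$. Unless stated otherwise, positive constants $c,C$ depend only on $d,\lambda,b$ and may change from line to line.

For finite $\Lambda\subset L_\eps$ and functions $\tau\ge0$ and $h$ on $\Lambda$, define a probability measure on $\R^\Lambda$ by
\begin{equation}\label{meas}
\nu_\Lambda^{\tau,h}(d\phi)\propto\exp\Big\{-\int_\Lambda\Big(\frac12\phi(-\Delta_\eps+a_\eps+\tau)\phi+\frac\lambda4\phi^4-h\phi\Big)dx\Big\}\prod_{x\in\Lambda}d\phi(x),
\end{equation}
where $\phi=0$ outside $\Lambda$. As $\Lambda\uparrow L_\eps$, the measures $\nu_\Lambda^{0,0}$ converge with all their moments to a measure $\nu_\eps$ which is invariant under the symmetries of the lattice (cf.\ section 2 of [Brydges,Fr\"ohlich,Sokal 83b]).

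A {\it $\Phi^4_d$ measure} is a Borel probability measure $\nu$ on $\cS'(\R^d)$ such that, along some sequence $\eps_k\to0$ and for every $g\in\cS(\R^d)$, the law of $\phi(g)=\int_{L_{\eps_k}}\phi g\,dx$ under $\nu_{\eps_k}$ converges to the law of $\phi(g)$ under $\nu$. Its {\it susceptibility} is
$$\chi(\nu)=\sup\{\nu(\phi(g)^2)\ :\ g\in C_0^\infty(\R^d),\ \|g\|_2=1\}.$$

\begin{remark}\rm
If the lattice susceptibilities are bounded, then limit points exist by the Bochner--Minlos theorem and have $\chi(\nu)<\infty$. This is so for the weakly coupled measures of [Brydges,Fr\"ohlich,Sokal 83b], which are those used in [AKYY 2021]. It is also so in the whole high temperature phase as defined in [Bauerschmidt,Dagallier 2024], since periodic two-point functions dominate those of \eqref{meas}.
\end{remark}

For open $O\subset\R^d$ let $\cF_O$ be the $\sigma$-field generated by $\phi(g)$, $g\in C_0^\infty(O)$. A function is {\it local} if it is $\cF_O$-measurable for some bounded $O$. By $\cF C_b^\infty$ we denote the cylinder functions $U(\phi(g_1),\dots,\phi(g_n))$ with $U\in C_b^\infty(\R^n)$ and $g_j\in C_0^\infty(\R^d)$. Balls $B(x,r)$ are closed. For closed $D\subset\R^d$ and $f\ge0$ put
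\begin{equation}\label{var}
\Ent_Df=\nu\Big(f\log\frac f{\nu(f|\cF_{D^c})}\Big)=\inf_g\ \nu\Big(f\log\frac fg-f+g\Big),
\end{equation}
where the infimum is over $\cF_{D^c}$-measurable $g>0$. This quantity increases with $D$, and $\Ent f=\Ent_{\R^d}f$ is the usual entropy.

The following is the main theorem of the paper.

\begin{theorem}\label{T1}
Let $\nu$ be a $\Phi^4_d$ measure, $d=2,3$, with $\chi(\nu)<\infty$. There is a constant $C_*\ge1$, depending only on $d,\lambda,b$ and $\chi(\nu)$, with the following property. Let $0<r\le1$, let $(D_i)$ be a locally finite family of closed subsets of $\R^d$, and let $w_i\ge0$ satisfy
\begin{equation}\label{cover}
\sum_{i\,:\,B(x,r)\subset D_i}w_i\ \ge\ 1,\qquad\forall x\in\R^d.
\end{equation}
Then for every bounded local $f\ge0$,
\begin{equation}\label{shearer}
\Ent f\ \le\ \frac{C_*}{r^2}\sum_iw_i\Ent_{D_i}f.
\end{equation}
\end{theorem}

Neither the hypothesis $\chi(\nu)<\infty$ nor the order $r^{-2}$ can be improved (cf.\ Remark \ref{R2}).

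\section{Proof of Theorem 1}

Put $S^\tau(x,y)=\nu_\Lambda^{\tau,0}(\phi(x)\phi(y))$, suppressing $\eps$ and $\Lambda$. We use the following known facts. The first three hold for any bare mass.

\smallskip\noindent
(F1)\quad (Griffiths inequalities, cf.\ [Glimm,Jaffe 87].) For $h=0$ all moments are non-negative. They increase with $\Lambda$ and decrease with $a_\eps+\tau$.

\smallskip\noindent
(F2)\quad ([Ding,Song,Sun 2023]; for $\Phi^4$ measures see section 2 of [Bauerschmidt,Dagallier 2024].) For every $h$, the covariance of $\phi(x)$ and $\phi(y)$ under $\nu_\Lambda^{\tau,h}$ lies between $0$ and $S^\tau(x,y)$.

\smallskip\noindent
(F3)\quad (Lebowitz inequality and first skeleton inequality, [Brydges,Fr\"ohlich,Sokal 83a].) For $\tau=h=0$, the joint cumulant of $\phi(x_1),\dots,\phi(x_4)$ lies between $-6\lambda\int\prod_jS^0(x_j,z)dz$ and $0$.

\smallskip\noindent
(F4)\quad (Theorem 6.1 of [Brydges,Fr\"ohlich,Sokal 83b], with lengths rescaled by $m$; cf.\ (5.44) of [AKYY 2021].) There are $m_0,K$, depending on $d,\lambda$, such that for $m\ge m_0$ and $\eps\le1/m$ the infinite volume two-point function $S^{[m]}(x-y)$ with bare mass $m^2+\kappa_\eps(m)$ satisfies
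$$\|S^{[m]}-G_m\|_1\le Km^{-4},\qquad\|S^{[m]}-G_m\|_\infty\le Km^{-1}.$$

Integration by parts gives the Schwinger--Dyson equation
\begin{equation}\label{SD}
\big((-\Delta_\eps+a_\eps+\tau)S^\tau(\cdot,y)\big)(x)+\lambda\,\nu_\Lambda^{\tau,0}(\phi(x)^3\phi(y))=\delta_y(x),\qquad x,y\in\Lambda.
\end{equation}

For $g\ge0$, (F3) gives $\nu_\eps(\phi(g)^4)\le3\nu_\eps(\phi(g)^2)^2$. By the Paley--Zygmund inequality, convergence in law therefore forces these moments to stay bounded along $\eps_k$. By (F1) the same is true for all $g\in\cS$. Hence $\nu_{\eps_k}(\phi(g)^2)\to\nu(\phi(g)^2)<\infty$ for every $\Phi^4_d$ measure.

\bigskip\noindent{\bf Estimates on the two-point function.}\quad
The first lemma is a variant of the inequality of [Simon 80] and [Lieb 80]. A change of mass takes the place of the separating surface, so that no negative power of $\eps$ appears.

\begin{lemma}\label{L1}
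If $0\le\tau\le\tau'$, then
\begin{equation}\label{res}
S^\tau(x,y)\le S^{\tau'}(x,y)+\int_\Lambda S^{\tau'}(x,z)(\tau'-\tau)(z)S^\tau(z,y)\,dz.
\end{equation}
\end{lemma}

\noindent{\bf Proof.}\quad
Let $X$ be the random walk generated by $\Delta_\eps$ and killed on leaving $\Lambda$, with local times $n_T(z)=\int_0^T\delta_z(X_u)du$. Let $Z(\tau)$ be the normalizing constant of \eqref{meas} for $h=0$. The random walk representation of [Brydges,Fr\"ohlich,Spencer 82] reads
$$S^\tau(x,y)=\int_0^\infty{\bf E}_x[\delta_y(X_T)\,\Xi_\tau(n_T)]\,dT,\qquad
\Xi_\tau(n)=e^{-\int((a_\eps+\tau)n+\lambda n^2)}\,\frac{Z(\tau+2\lambda n)}{Z(\tau)}.$$
Put $\rho=\tau'-\tau$. For $n,n'\ge0$ we have
\begin{equation}\label{xi}
\Xi_\tau(n+n')=\Xi_\tau(n)\,\Xi_{\tau+2\lambda n}(n'),\qquad e^{-\int\rho n}\,\Xi_\tau(n)\le\Xi_{\tau'}(n).
\end{equation}
The identity is immediate. The inequality holds because the derivative of $\log(Z(\tau+2\lambda n)/Z(\tau))$ in $\tau(z)$ is $\frac12\eps^d(S^\tau-S^{\tau+2\lambda n})(z,z)\ge0$. Insert
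$$1=e^{-\int\rho n_T}+\int_0^T\rho(X_u)e^{-\int\rho n_u}du$$
into the representation of $S^\tau(x,y)$. The first term contributes at most $S^{\tau'}(x,y)$. By the Markov property at time $u$ and the identity in \eqref{xi}, the second contributes
$$\int_0^\infty{\bf E}_x\big[\rho(X_u)e^{-\int\rho n_u}\,\Xi_\tau(n_u)\,S^{\tau+2\lambda n_u}(X_u,y)\big]du.$$
Now use $S^{\tau+2\lambda n_u}\le S^\tau$ and the inequality in \eqref{xi}.\bsquare

\begin{lemma}\label{L2}
There is $t_*\ge1$, depending only on $d,\lambda,b$, such that for all $\eps,\Lambda,x$ and constant $\tau=t$,
\begin{align}
\int S^t(x,y)\,dy&\le t^{-1}+Ct^{-3/2}\le2t^{-1},&&t\ge t_*,\label{chi}\\
\int S^t(x,y)\,e^{c\sqrt t\,|x-y|}dy&\le Ct^{-1},&&t_*\le t\le\eps^{-2}.\label{decay}
\end{align}
Moreover $\eps^2|a_\eps|\le1$ if $\eps^{-2}\ge t_*$.
\end{lemma}

\noindent{\bf Proof.}\quad
For $m\ge1$ the free lattice propagator satisfies the standard bounds $0\le G_1-G_m\le Cm$, $\|G_m\|_2\le C$, $|x|G_m(x)\le C$ and $G_1\le C/\eps$. Hence, for some $C_1$,
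\begin{equation}\label{ct}
|\kappa_\eps(m)-a_\eps|\le C_1m,\qquad|a_\eps|\le C_1/\eps.
\end{equation}
We take $t_*\ge4C_1^2$, which gives the last assertion, and enlarge $t_*$ as needed. Put $m^2=t-C_1\sqrt t\ge t/2$.

If $t\ge\eps^{-2}$, then $a_\eps+t\ge m^2$. Integrate \eqref{SD} over $x\in\Lambda$. The terms containing $-\Delta_\eps$ and $\lambda$ are non-negative, so $\int S^t(x,y)dx\le m^{-2}$. This gives \eqref{chi}.

If $t\le\eps^{-2}$, then $m\eps\le1$ and $a_\eps+t\ge m^2+\kappa_\eps(m)$. So $S^t(x,y)\le S(x-y)$ with $S=S^{[m]}$, and (F4) gives \eqref{chi}. For \eqref{decay} we use a continuity argument in the manner of [Brydges,Fr\"ohlich,Sokal 83b]. By \eqref{SD} and (F3) for the bare mass $m^2+\kappa_\eps(m)$, in the limit $\Lambda\uparrow L_\eps$,
\begin{equation}\label{levy}
(-\Delta_\eps+M)S(x)-6\lambda^2\int S(z)^3\big(S(x-z)-S(x)\big)dz\le\delta_0(x),
\end{equation}
where
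$$M=m^2+3\lambda(S-G_m)(0)-6\lambda^2\int(S^3-G_m^3)dz\ \ge\ m^2-C.$$
The last bound follows from (F4), which gives $\|S-G_m\|_\infty+\|S\|_2\le C$.

For $R\ge0$ let $\theta_R$ be the convolution of $\min(|\cdot|,R)$ with a fixed smooth probability density supported in the unit ball. Its first and second derivatives are bounded uniformly in $R$. For $0<\beta\le1$ put $w(x)=\exp\theta_R(\beta mx)$. Then $w(0)\le e$, and $w(x+sz)\le e^3w(x)w(z)$ for $|s|\le1$. Consequently
$$|w(x+z)+w(x-z)-2w(x)|\le C\min(\beta^2m^2|z|^2,1)\,w(x)w(z).$$
In particular $|\Delta_\eps w|\le C\beta^2m^2w$. Also, by (F4),
$$\min(m^2|z|^2,1)S(z)^2\le2m^2|z|^2G_m(z)^2+2K^2\le Cm^2.$$
Integrate \eqref{levy} against the bounded function $w$, using that $S$ is even. For $Q_R=\int Sw\,dx$ we get
$$(M-C\beta^2m^2)Q_R\le e+C_2m^2Q_R^2.$$
Fix $\beta$ small. For large $m$ the left hand side is at least $\frac12m^2Q_R$, so $Q_R$ cannot lie in the non-empty interval $(4em^{-2},(4C_2)^{-1}]$. As $Q_R$ is continuous in $R$ and $Q_0\le2m^{-2}$, we have $Q_R\le4em^{-2}$ for all $R$. Letting $R\to\infty$ proves \eqref{decay}.\bsquare

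The next lemma transfers the hypothesis of Theorem \ref{T1} to the lattice.

\begin{lemma}\label{L3}
Let $\chi(\nu)<\infty$ and $\bar\chi=2\chi(\nu)+3$. For all $\eps$ in a subsequence of $(\eps_k)$,
\begin{equation}\label{chibar}
\int_\Lambda S^0(x,y)\,dy\le\bar\chi,\qquad\forall\Lambda,\ \forall x\in\Lambda.
\end{equation}
\end{lemma}

\noindent{\bf Proof.}\quad
Regard $\Sigma_k(dz)=\nu_{\eps_k}(\phi(0)\phi(z))dz$ as a measure on $\R^d$ carried by $L_{\eps_k}$. For $g\in C_0^\infty$, $\nu_{\eps_k}(\phi(g)^2)$ is the $\Sigma_k$-integral of $z\mapsto\int_{L_{\eps_k}}g(x)g(x+z)dx$, and these Riemann sums converge uniformly. So the $\Sigma_k$ are locally bounded. Along a subsequence they converge vaguely to a measure $\Sigma$ with
$$\nu(\phi(g)^2)=\int\int_{\R^d}g(x)g(x+z)\,dx\,\Sigma(dz).$$
Take $g=n^{-d/2}g_0(\cdot/n)$ with $g_0\ge0$, $\|g_0\|_2=1$, and let $n\to\infty$. Fatou's lemma gives $\Sigma(\R^d)\le\chi(\nu)$.

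Fix $\eps=\eps_k$ with $\eps^{-2}\ge t_*$, and fix $\Lambda$. Let $\chi_\Lambda$ be the maximum of the left hand side of \eqref{chibar}, attained at $x$. For $R>0$ put
$$\rho(z)=t_*I_{\{|z-x|>R\}},\qquad J=\int_{|z-x|>R}S^\rho(x,z)dz.$$
Lemma \ref{L1} for the pair $0\le\rho$ gives
$$\chi_\Lambda\le\Sigma_k(B(0,R))+J+t_*J\chi_\Lambda.$$
Lemma \ref{L1} for the pair $\rho\le t_*$ gives
$$S^\rho(z,x)\le S^{t_*}(z,x)+t_*\int_{|y-x|\le R}S^{t_*}(z,y)S^0(y,x)dy.$$
We integrate this over $|z-x|>2R$ and use \eqref{decay}, obtaining
$$J\le\Sigma_k(\{R\le|z|\le2R\})+Ce^{-cR}\big(1+\Sigma_k(B(0,R))\big).$$
Since $\Sigma$ is finite, we can fix $R$ so that $J\le1/(2t_*)$ and $\Sigma_k(B(0,R))\le\chi(\nu)+1$ for all large $k$ and all $\Lambda$. Then $\chi_\Lambda\le\bar\chi$.\bsquare

\noindent{\bf The entropy revealed by a noisy observation.}\quad
Let $P=\nu_\Lambda^{\tau,h}$. We use the notation \eqref{var} also for $P$, conditioning on the variables $\phi(x)$, $x\in\Lambda\setminus D$, and write $\Ent^P_D$ if the measure has to be specified. Up to the end of Lemma \ref{L6}, $f$ is a function on $\R^\Lambda$ bounded between two positive constants, and by homogeneity we may assume $P(f)=1$. If $E_A$ is the conditional expectation given $\phi|_A$, then
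\begin{equation}\label{chain}
\Ent f=\Ent(E_Af)+\Ent_{\Lambda\setminus A}f.
\end{equation}

Put $\xi_x=\eps^{d/2}\phi(x)$. For $\sigma\in[0,\infty)^\Lambda$ we observe
$$Y_x=\sigma_x\xi_x+\sqrt{\sigma_x}\,W_x,\qquad x\in\Lambda,$$
where the $W_x$ are standard Gaussian variables, independent of each other and of $\phi$. By Bayes' formula the conditional law of $\phi$ given $Y=y$ is
\begin{equation}\label{post}
P^y=\nu_\Lambda^{\tau+\sigma,\,h+\eps^{-d/2}y}.
\end{equation}
Let $H(\sigma)$ be the relative entropy of the law of $Y$ under $fP$ with respect to its law under $P$. Then $H(0)=0$ and
\begin{equation}\label{rest}
\Ent f-H(\sigma)=E\big[\Ent^{P^Y}f\big]\ge0.
\end{equation}
If $\sigma_x\to\infty$ for all $x\in A$, then $Y_x/\sigma_x\to\xi_x$ on $A$. Relative entropy decreases under maps and is weakly lower semicontinuous, so in this case
\begin{equation}\label{lsc}
\liminf H(\sigma)\ge\Ent(E_Af).
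\end{equation}

\begin{lemma}\label{L4}
The function $H$ is $C^2$ on $[0,\infty)^\Lambda$. With $\partial_A=\sum_{x\in A}\partial/\partial\sigma_x$ we have, for all $A,A'\subset\Lambda$,
\begin{equation}\label{super}
\partial_AH\ge0,\qquad\partial_A\partial_{A'}H\ge-2\,\|I_AS^{\tau+\sigma}I_{A'}\|\,(\partial_AH)^{1/2}(\partial_{A'}H)^{1/2}.
\end{equation}
\end{lemma}

\noindent{\bf Proof.}\quad
Let $p(\sigma,y)=P(\exp\sum_x(y_x\xi_x-\frac12\sigma_x\xi_x^2))$, and define $q$ in the same way from $fP$. Write $\nabla_x=\partial/\partial y_x$. Both functions are annihilated by $\partial/\partial\sigma_x+\frac12\nabla_x^2$ for each $x$. For a function $\Psi(\sigma,y)$ put $\langle\Psi\rangle=E[(q\Psi)(\sigma,\sqrt\sigma W)]$. The heat equation for the Gaussian density gives
\begin{equation}\label{gen}
\frac\partial{\partial\sigma_x}\langle\Psi\rangle=\langle{\cal A}_x\Psi\rangle,\qquad
{\cal A}_x=\frac\partial{\partial\sigma_x}+\frac12\nabla_x^2+(\nabla_x\log q)\nabla_x.
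\end{equation}
This is legitimate for the functions below. Indeed, owing to the quartic term in \eqref{meas}, $q\le\exp({\rm const}\,(1+|y|^{4/3}))$, while $\log p$, $\log q$ and their derivatives grow at most polynomially in $y$, locally uniformly in $\sigma$.

Let $g=\log(q/p)$ and $u_x=\nabla_xg$, so that $H=\langle g\rangle$. We compute
$${\cal A}_zg=-\tfrac12(\nabla_z\log q)^2+\tfrac12(\nabla_z\log p)^2+(\nabla_z\log q)u_z=\tfrac12u_z^2.$$
Applying $\nabla_x$ gives ${\cal A}_zu_x+(\nabla_x\nabla_z\log q)u_z=u_z\nabla_xu_z$, that is,
$${\cal A}_zu_x=-\Gamma_{xz}u_z,\qquad\Gamma_{xz}=\nabla_x\nabla_z\log p.$$
Hence, by \eqref{gen},
$$\frac{\partial H}{\partial\sigma_x}=\frac12\langle u_x^2\rangle,\qquad
\frac{\partial^2H}{\partial\sigma_z\partial\sigma_x}=\frac12\langle(\nabla_zu_x)^2\rangle-\langle u_x\Gamma_{xz}u_z\rangle.$$
The matrix $\Gamma$ is the covariance of $\xi$ under \eqref{post}; it does not involve $f$. By (F2), $0\le\Gamma_{xz}\le\eps^dS^{\tau+\sigma}(x,z)$. Therefore
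$$\sum_{x\in A,\,z\in A'}u_x\Gamma_{xz}u_z\le\|I_AS^{\tau+\sigma}I_{A'}\|\Big(\sum_{x\in A}u_x^2\Big)^{1/2}\Big(\sum_{z\in A'}u_z^2\Big)^{1/2},$$
and the Cauchy--Schwarz inequality proves \eqref{super}.\bsquare

We shall bound operator norms by the Schur test: a symmetric non-negative kernel has norm at most its largest row integral.

\begin{lemma}\label{L5}
There is $K_0\ge81t_*$, depending only on $d,\lambda,b$, with the following property. Let $0<\ell\le1$, $t_0=K_0\ell^{-2}\le\eps^{-2}$ and $P=\nu_\Lambda^{t_0,h}$, with $\Lambda$ and $h$ arbitrary. If $A,A'\subset\Lambda$ and $\dist(A,A')\ge5\ell$, then
$$\Ent f\le2\big(\Ent_{\Lambda\setminus A}f+\Ent_{\Lambda\setminus A'}f\big).$$
\end{lemma}

\noindent{\bf Proof.}\quad
We may assume that $A$ and $A'$ are not empty. In this proof $c,C$ do not depend on $K_0$. On $\Lambda$ put $\varrho=\dist(\cdot,A)$ and $V=t_0(\ell/\varrho)^4$, with $V=\infty$ on $A$. For $s\ge t_0$ define
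$$\sigma^s=(\min(s,V)-t_0)_+,\qquad\ell_s=\ell\,(t_0/s)^{1/4},\qquad A_s=\{V>s\}=\{\varrho<\ell_s\}.$$
Then $\sigma^{t_0}=0$, and $d\sigma^s/ds=I_{A_s}$ except at finitely many $s$. Define $\varrho'$, $\sigma'^{\,t}$ and $A'_t$ from $A'$ in the same way. Put
$$\tau=t_0+\sigma^s+\sigma'^{\,t},\qquad k(s,t)=\|I_{A_s}S^\tau I_{A'_t}\|.$$
We claim that $k(s,t)\le\omega(s)\omega(t)$, where
\begin{equation}\label{omega}
\omega(s)=\frac{C\,t_0^{-1/2}}{1+\eps^2s}\exp\Big\{-c\sqrt{K_0}\Big(\frac{\min(s,\eps^{-2})}{t_0}\Big)^{1/4}\Big\}.
\end{equation}

By symmetry let $s\ge t$, and put $v=\min(s,\eps^{-2})\ge t_0$. Since $\ell\ge\eps$ and $\ell_v^4\ge K_0\ell^2\eps^2$, we have $\eps\le\ell_v\le\ell$. Thus $N=\{\varrho\le2\ell_v\}$ and $N'=\{\varrho'\le2\ell\}$ contain $A_s$ and $A'_t$, respectively, together with their nearest neighbours in $\Lambda$.

On $\{\varrho\le3\ell_v\}$ we have $\tau\ge\min(s,V)\ge v/81$. Lemma \ref{L1} with $\tau'=\max(\tau,v/81)$, and (F1), therefore give the inequality of kernels
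$$S^\tau\le S^{v/81}+v\,S^{v/81}\,I_{\{\varrho>3\ell_v\}}\,S^{t_0}.$$
Both $N'$ and $\{\varrho>3\ell_v\}$ are at distance at least $\ell_v$ from $N$, and $t_*\le v/81\le\eps^{-2}$. So Lemma \ref{L2} yields
\begin{equation}\label{screen}
\|I_NS^\tau I_{N'}\|\le\frac Cv\,e^{-c\sqrt v\,\ell_v}\Big(1+\frac{2v}{t_0}\Big)\le\frac C{t_0}\exp\big\{-c\sqrt{K_0}\,(v/t_0)^{1/4}\big\}.
\end{equation}
Next, \eqref{SD}, (F1) and $\eps^2|a_\eps|\le1$ give, for $x\ne y$,
$$(1+\eps^2\tau(x))\,S^\tau(x,y)\le\sum_{|x'-x|=\eps}S^\tau(x',y).$$
We use this in both variables. As $\tau\ge s$ on $A_s$ and $\tau\ge t$ on $A'_t$, we get
$$k(s,t)\le\frac{(2d)^2\,\|I_NS^\tau I_{N'}\|}{(1+\eps^2s)(1+\eps^2t)}.$$
Together with \eqref{screen} and $v\ge\min(t,\eps^{-2})$ this proves the claim.

Splitting the integral at $s=\eps^{-2}$, we find
$$\eta:=\int_{t_0}^\infty\omega(s)^2ds\le C\int_1^\infty e^{-c\sqrt{K_0}\,u^{1/4}}du+C\sup_{u\ge1}u\,e^{-c\sqrt{K_0}\,u^{1/4}}.$$
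Fix $K_0$ so large that $\eta\le\frac14$. For $F(s,t)=H(\sigma^s+\sigma'^{\,t})$, Lemma \ref{L4} gives
$$-\partial_s\partial_tF\le2\omega(s)\omega(t)(\partial_sF\,\partial_tF)^{1/2}\le\omega(t)^2\partial_sF+\omega(s)^2\partial_tF.$$
Integrate over $[t_0,T]^2$. Since $F(t_0,t_0)=0$ and $0\le F\le\Ent f$, we obtain
$$F(T,t_0)+F(t_0,T)\le F(T,T)+2\eta\Ent f\le\tfrac32\Ent f.$$
Let $T\to\infty$. By \eqref{lsc}, $\Ent(E_Af)+\Ent(E_{A'}f)\le\frac32\Ent f$. By \eqref{chain} this is the assertion.\bsquare

\begin{lemma}\label{L6}
Assume \eqref{chibar}, and let $r$, $D_i$, $w_i$ be as in Theorem \ref{T1}. If $\eps\le r/(15\sqrt{K_0})$, then \eqref{shearer} holds for every measure $\nu_\Lambda^{0,h}$, with a constant $C_*\ge1$ depending only on $d,\lambda,b,\bar\chi$.
\end{lemma}

\noindent{\bf Proof.}\quad
Let $\ell=r/15$ and $t_0=K_0\ell^{-2}\le\eps^{-2}$.

We first treat $P=\nu_\Lambda^{t_0,h}$, by a reduction to product measures as in [Caputo,Parisi 2021]. For $j=1,\dots,d$ and $\iota=0,1$ let
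$$U_j^\iota=\{x\in\R^d\ :\ x_j\in10\ell\iota+[0,15\ell)+20\ell\Z\}.$$
The complements of $U_j^0$ and $U_j^1$ are at distance $5\ell$. For $\Lambda'\subset\Lambda$, the conditional law of $\phi|_{\Lambda'}$ given the other variables is $\nu_{\Lambda'}^{t_0,h'}$ for some $h'$. Applying Lemma \ref{L5} to it and averaging, we get
$$\Ent_{\Lambda'}f\le2\big(\Ent_{\Lambda'\cap U_j^0}f+\Ent_{\Lambda'\cap U_j^1}f\big).$$
Iteration over $j$ gives $\Ent f\le2^d\sum_U\Ent_Uf$, where $U$ runs over the $2^d$ sets $U_1^{\iota_1}\cap\dots\cap U_d^{\iota_d}$. Each $U$ is a union of cubes of side $15\ell$ at mutual distance at least $5\ell>\eps$. Given the field outside $U$, the fields in these cubes are independent.

Let $U[D_i]$ be the union of those cubes of $U$ that lie in $D_i$. Each cube is contained in a ball of radius $r$, so by \eqref{cover} it belongs to sets $U[D_i]$ of total weight at least $1$. Under this condition Shearer's inequality for product measures (cf.\ (3) in [Caputo,Salez 2024]) states that $\Ent_Uf\le\sum_iw_i\Ent_{U[D_i]}f$. Hence
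\begin{equation}\label{massive}
\Ent^Pf\le4^d\sum_iw_i\Ent^P_{D_i}f\qquad\mbox{for }P=\nu_\Lambda^{t_0,h}.
\end{equation}

Now let $P=\nu_\Lambda^{0,h}$. We remove the added mass by the entropy conservation argument of [Chen,Eldan 2022]. Constants $C'$ may depend also on $\bar\chi$. Write $H(t)$ for $H(\sigma)$ with $\sigma\equiv t$. By \eqref{chibar}, (F1) and \eqref{chi},
$$\|S^t\|\le(1+t)^{-1}+C'(1+t)^{-3/2},\qquad t\ge0.$$
Lemma \ref{L4} with $A=A'=\Lambda$ reads $H''\ge-2\|S^t\|H'$. Thus $(1+s)^2H'(s)\le C'(1+t)^2H'(t)$ for $s\le t$. Dividing by $(1+s)^2$ and integrating over $s\in[0,t_0]$ and $t\in[t_0,2t_0]$, we get
$$H(t_0)\le C't_0\big(H(2t_0)-H(t_0)\big)\le C't_0\big(\Ent f-H(t_0)\big).$$
By \eqref{rest}, $\Ent f\le C't_0\,E[\Ent^{P^Y}f]$, where $Y$ is the observation with $\sigma\equiv t_0$. By \eqref{post}, the bound \eqref{massive} applies to every $P^Y$. Finally $E[\Ent_D^{P^Y}f]\le\Ent_D^Pf$, because $E[P^Y]=P$ and the infimum in \eqref{var} is concave in the measure. As $t_0=225K_0r^{-2}$, the lemma follows.\bsquare

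\noindent{\bf Passage to the continuum.}\quad
Let $f\in\cF C_b^\infty$ be bounded below by a positive constant. Only finitely many $D_i$ meet the supports of its test functions. For the other indices $\Ent_{D_i}f=0$, both on the lattice and in the continuum, and we discard them. For each remaining $i$ let $g_i\in\cF C_b^\infty$ be bounded below by a positive constant, with test functions supported in $D_i^c$. By Lemmas \ref{L3} and \ref{L6} and \eqref{var}, for small $\eps$ in the subsequence and $P=\nu_\Lambda^{0,0}$,
$$\Ent^Pf\le C_*r^{-2}\sum_iw_i\,P\big(f\log(f/g_i)-f+g_i\big).$$
Only bounded continuous cylinder functions occur here. Letting $\Lambda\uparrow L_\eps$ and then $\eps\to0$, we obtain the same inequality for $\nu$. Let $g_i$ tend to $\nu(f|\cF_{D_i^c})$ in probability, staying between two positive constants. This proves \eqref{shearer} for $f$.

If $O$ is bounded, a bounded $\cF_O$-measurable $f\ge0$ is a bounded limit in probability of such cylinder functions with test functions supported in $O$. Both sides of \eqref{shearer} pass to the limit. This completes the proof of Theorem \ref{T1}.\bsquare

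To deduce \eqref{balls}, apply Theorem \ref{T1}, with $r/2$ in place of $r$, to the balls $B(x+z,r)$, $z\in\frac r2\Z^d$, with unit weights. Averaging over $x\in[0,r/2)^d$ gives \eqref{balls} with
\begin{equation}\label{gamma}
\gamma=2^{-d-2}C_*^{-1}.
\end{equation}

\section{The non-local forms and their strict quasi-regularity}

In this section $\nu$ is any $\Phi^4_d$ measure. For closed $D$ let $\nu_D(\phi,d\phi')$ be a regular conditional distribution of $\nu$ given $\cF_{D^c}$. For $u,v\in L^2(\nu)$ define
\begin{equation}\label{cov}
\Cov_D(u,v)=\frac12\iint\big(u(\phi)-u(\phi')\big)\big(v(\phi)-v(\phi')\big)\,\nu_D(\phi,d\phi')\,\nu(d\phi).
\end{equation}
The jump $\phi'-\phi$ is supported in $D$. The number $\Var_Du=\Cov_D(u,u)$ is the infimum of $\|u-v\|_2^2$ over $v\in\cF C_b^\infty$ with test functions supported in $D^c$. In particular $\Var_{B(x,r)}u$ is upper semicontinuous, hence measurable, in $(x,r)$. The same argument applies to $\Ent_{B(x,r)}f$.

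For a probability measure $\pi$ on $(0,1]$ we define
\begin{equation}\label{form}
\cE_\pi(u,v)=\int_{(0,1]}\frac1{r^{d+2}}\int_{\R^d}\Cov_{B(x,r)}(u,v)\,dx\,\pi(dr),\qquad\cE_\pi(u)=\cE_\pi(u,u).
\end{equation}
If $\pi$ is a point mass, all balls have the same radius. The {\it form of order $\alpha$}, $0<\alpha<2$, is given by
$$\pi(dr)=(2-\alpha)r^{1-\alpha}dr.$$
For this choice a given point is covered by resampled balls of radius $r$ at a rate proportional to $r^{-1-\alpha}dr$, as for an $\alpha$-stable L\'evy measure.

Let $(e_i)$ be the Hermite basis of $L^2(\R^d)$ and $\beta_i$ the corresponding eigenvalues of $(-\Delta+|x|^2)^{-d}$, so that $\sum_i\beta_i^2<\infty$. Let $\cH_{-n}\subset\cS'$ be the Hilbert space with norm $\|\phi\|_{-n}^2=\sum_i\beta_i^{2n}\phi(e_i)^2$. The seminorm $g\mapsto\nu(\phi(g)^2)^{1/2}$ is finite and lower semicontinuous on the Fr\'echet space $\cS$, hence continuous. We can therefore fix $n\ge1$ with $\nu(\|\phi\|_{-n}^2)<\infty$. If $\chi(\nu)<\infty$, we take $n=1$.

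\begin{theorem}\label{T2}
For every $\Phi^4_d$ measure $\nu$ and every $\pi$ the following hold.\\
i)\quad $(\cE_\pi,\cF C_b^\infty)$ is finite and closable in $L^2(\nu)$. Its closure $(\cE_\pi,\cD(\cE_\pi))$ is a Dirichlet form, given by \eqref{form} on its whole domain.\\
ii)\quad For $g\in\cS$ we have $\phi(g)\in\cD(\cE_\pi)$ and
\begin{equation}\label{lin}
\cE_\pi(\phi(g))\le4^{d+1}\|g\|_2^2.
\end{equation}
iii)\quad $(\cE_\pi,\cD(\cE_\pi))$ is strictly quasi-regular on $L^2(\cH_{-n-1};\nu)$.
\end{theorem}

We need the infrared bound of [Fr\"ohlich,Simon,Spencer 76] in one direction. Since our boundary conditions are not periodic, we recall the argument.

\begin{lemma}\label{L7}
For $\psi\in C_0^\infty(\R^d)$ we have $\nu(\phi(\partial_1\psi)^2)\le\|\psi\|_2^2$.
\end{lemma}

\noindent{\bf Proof.}\quad
Let $\Lambda=\eps\{-j,\dots,j\}\times\Lambda_\perp$. The transfer operator of $\nu_\Lambda^{0,0}$ in the first direction is ${\sf T}={\sf MKM}$ on $L^2(\R^{\Lambda_\perp})$. Here $\sf M$ is multiplication by a positive, rapidly decreasing function and $\sf K$ is a Gaussian convolution. It is compact and positive, with a simple top eigenvalue and a positive unit eigenvector $\Omega$.

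Let $\partial_1^\eps$ be the forward difference quotient. Inserting the factor $\exp\int(\psi\,\partial_1^\eps\phi-\frac12\psi^2)dx$ replaces finitely many factors $\sf T$ by operators ${\sf MK}^{1/2}{\sf UK}^{1/2}{\sf M}$, with $\sf U$ a translation. These have norm at most $\|{\sf T}\|$. As $j\to\infty$, the expectation of the factor therefore tends to $(\Omega,{\sf R}\Omega)$ for a contraction $\sf R$, which is at most $1$. Expanding to second order in $\psi$, we see that $\int\psi\,\partial_1^\eps\phi\,dx$ has second moment at most $\int\psi^2dx$ in the limit state. Now let $\Lambda_\perp$ increase to $(\eps\Z)^{d-1}$, sum by parts, and let $\eps=\eps_k\to0$. The error made in replacing a difference quotient of $\psi$ by $\partial_1\psi$ tends to zero, by (F1) and the boundedness of second moments.\bsquare

\noindent{\bf Proof of Theorem 2.}\quad
Let $g\in C_0^\infty$. Take a smooth function $0\le\zeta\le1$ supported in $[-2,2]^d$ and equal to $1$ near $B(0,1)$, and put
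$$\psi(z)=\zeta\Big(\frac{z-x}r\Big)\int_{x_1}^{z_1}g(s,z_2,\dots,z_d)\,ds.$$
Then $g-\partial_1\psi\in C_0^\infty(B(x,r)^c)$. By Lemma \ref{L7} and the Cauchy--Schwarz inequality,
$$\Var_{B(x,r)}\phi(g)\le\nu(\phi(\partial_1\psi)^2)\le\|\psi\|_2^2\le4r^2\int_{x+[-2r,2r]^d}g(z)^2dz.$$
Integration over $x$ and $r$ gives \eqref{lin} for $g$. If $U:\R^j\to\R$ is $1$-Lipschitz, then by \eqref{cov}
\begin{equation}\label{lip}
\cE_\pi\big(U(\phi(g_1),\dots,\phi(g_j))\big)\le4^{d+1}\sum_{i=1}^j\|g_i\|_2^2.
\end{equation}
So $\cE_\pi$ is finite on $\cF C_b^\infty$, which is dense in $L^2(\nu)$. By Fatou's lemma $\cE_\pi$ is lower semicontinuous on $L^2(\nu)$, hence closed on the set where it is finite. Its restriction to $\cF C_b^\infty$ is thus closable, and it is Markovian by \eqref{cov}. This proves i).

By Lemma I-2.12 of [Ma,R\"ockner 92], an $L^2$ limit of elements of $\cD(\cE_\pi)$ with bounded energies lies in $\cD(\cE_\pi)$, and the Ces\`aro means of a subsequence converge in the form norm. Hence the function in \eqref{lip} lies in $\cD(\cE_\pi)$, and \eqref{lip} holds, for all $1$-Lipschitz $U$ and all $g_i\in\cS$. This proves ii). Taking $g_i=\beta_i^ne_i$, $U$ the Euclidean norm and $j\to\infty$, we also get $\|\cdot\|_{-n}\in\cD(\cE_\pi)$.

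For iii), the sets $K_M=\{\|\phi\|_{-n}\le M\}$, $M\in{\mathbb N}$, are compact in $\cH_{-n-1}$. For $u\in\cF C_b^\infty$ the functions $u\cdot(1-\|\phi\|_{-n}/M)_+$ belong to $\cD(\cE_\pi)$ and vanish outside $K_M$. They have bounded energies and converge to $u$ in $L^2(\nu)$. Passing to Ces\`aro means, we see that $(K_M)$ is an $\cE_\pi$-nest. The core $\cF C_b^\infty$ consists of continuous functions, and a countable subset of it separates points. So the form is quasi-regular. As $1\in\cD(\cE_\pi)$, it is strictly quasi-regular by Proposition V-2.15 of [Ma,R\"ockner 92].\bsquare

\section{Associated Markov processes and contractivity properties}

Let $(T_t)_{t\ge0}$ be the semigroup of $(\cE_\pi,\cD(\cE_\pi))$. By Theorem \ref{T2} and Theorem V-2.13 of [Ma,R\"ockner 92], the form is properly associated with an $\cH_{-n-1}$-valued Hunt process. Since $\cE_\pi(1)=0$, we have $T_t1=1$, and $\nu$ is invariant and reversible. The next theorem answers problems 1) and 2) of the introduction.

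\begin{theorem}\label{T3}
Let $\nu$ be a $\Phi^4_d$ measure, $d=2,3$, and $\pi$ a probability measure on $(0,1]$. The following are equivalent.\\
i)\quad $\chi(\nu)<\infty$.\\
ii)\quad There is $\gamma>0$ such that $\Ent(T_tf)\le e^{-\gamma t}\Ent f$ for all $t\ge0$ and all probability densities $f$ with respect to $\nu$.\\
iii)\quad $(\cE_\pi,\cD(\cE_\pi))$ has a spectral gap: $\Var u\le{\rm const}\cdot\cE_\pi(u)$ for all $u\in\cD(\cE_\pi)$.\\
If they hold, $\gamma$ can be taken as in \eqref{gamma}. In particular it can be taken independent of the order $\alpha\in(0,2)$.
\end{theorem}

\noindent{\bf Proof.}\quad
Assume i). Jensen's inequality gives $\Ent_Df\le\Cov_D(f,\log f)$. Integrating \eqref{balls} against $\pi$, we get the modified logarithmic Sobolev inequality
\begin{equation}\label{mlsi}
\gamma\Ent f\le\cE_\pi(f,\log f)
\end{equation}
for cylinder functions bounded below by a positive constant.

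Let $f\in\cD(\cE_\pi)$ with $\delta\le f\le1/\delta$ for some $\delta>0$. Choose $f_j\in\cF C_b^\infty$ converging to $f$ in the form norm. After composing with a smooth contraction that is the identity on $[\delta,1/\delta]$, we may assume $\delta/2\le f_j\le2/\delta$. Then $\log f_j$ is bounded in $\cD(\cE_\pi)$ and converges to $\log f$ in $L^2$, hence weakly in $\cD(\cE_\pi)$. So \eqref{mlsi} holds for $f$. Since $\frac d{dt}\Ent(T_tf)=-\cE_\pi(T_tf,\log T_tf)$ for $t>0$, we obtain ii) for all $f$ bounded between positive constants. The general case follows by truncation and lower semicontinuity of the entropy.

Assume ii). Taking $f=1+\delta u$ with $u$ bounded and centred, and letting $\delta\to0$, we get $\Var(T_tu)\le e^{-\gamma t}\Var u$. This gives iii). Finally iii), applied to the centred variable $\phi(g)$, gives i) by \eqref{lin}.\bsquare

\begin{remark}\label{R2}\rm
i)\quad The measure $\nu$ is not a point mass, so under the conditions of Theorem \ref{T3} the process does move. Indeed, by \eqref{ct}, (F1) and (F4), the two-point function of $\nu_\eps$ dominates $G_m-K/m$ for a fixed large $m$ and all small $\eps$, and the continuum free propagator diverges at the origin.\\
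ii)\quad Suppose that $\Ent f\le\Theta\,r^{-d}\int\Ent_{B(x,r)}f\,dx$ for all bounded local $f\ge0$, for some $\Theta$ and $r\le1$. Linearizing at $f=1$ and applying \eqref{lip} to truncations of $\phi(g)$ gives $\chi(\nu)\le4^{d+1}\Theta r^2$. Thus finite susceptibility is necessary in Theorem \ref{T1}, and the order $r^{-2}$ is optimal.
\end{remark}

Applied to coverings by two sets, the factorization inequality gives Nelson's estimate for the interacting field. The regions may be unbounded and of any shape, and there is no prefactor.

\begin{theorem}\label{T4}
Let $\chi(\nu)<\infty$ and $\gamma_1=(64C_*)^{-1}$. Let $O,O'\subset\R^d$ be open sets with $\dist(O,O')\ge R>0$. If $F$ is $\cF_O$-measurable and $F'$ is $\cF_{O'}$-measurable, then
\begin{equation}\label{hyper}
\nu(|FF'|)\le\|F\|_p\|F'\|_q
\end{equation}
for all $p,q\in(1,\infty)$ with $(p-1)(q-1)\ge e^{-\gamma_1\min(R,R^2)}$. In particular, for $F,F'\in L^2(\nu)$,
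\begin{equation}\label{rho}
|\Cov(F,F')|\le e^{-\frac12\gamma_1\min(R,R^2)}(\Var F)^{1/2}(\Var F')^{1/2}.
\end{equation}
\end{theorem}

\noindent{\bf Proof.}\quad
By density it suffices to prove \eqref{hyper} for cylinder functions. Hence it suffices to prove it for $P=\nu_\Lambda^{0,0}$, with $\eps$ small and in the subsequence of Lemma \ref{L3}.

Let $A,A'\subset\Lambda$ be at distance at least $R_0$, where $0<R_0\le2$. Every ball of radius $R_0/4$ lies in $\{\dist(\cdot,A)\ge R_0/4\}$ or in $\{\dist(\cdot,A')\ge R_0/4\}$. Lemma \ref{L6} for these two sets, and \eqref{chain}, give
\begin{equation}\label{sub}
\Ent(E_Af)+\Ent(E_{A'}f)\le p_0\Ent f,\qquad p_0=2-\frac{R_0^2}{16C_*}\in(1,2).
\end{equation}
We use the duality of [Carlen,Cordero-Erausquin 2009]. Let $F,F'$ be functions of $\phi|_A$ and $\phi|_{A'}$, bounded between positive constants, and let $f=FF'/P(FF')$. The variational formula for the entropy gives $p_0P(f\log F)\le\Ent(E_Af)+\log P(F^{p_0})$, and likewise for $F'$. So by \eqref{sub},
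$$\log P(FF')=P(f\log F)+P(f\log F')-\Ent f\le\log\big(\|F\|_{p_0}\|F'\|_{p_0}\big).$$
Thus $E_AE_{A'}$ is a contraction from $L^{p_0}$ to its dual space. It is also a contraction on $L^1$ and on $L^\infty$. Put $\theta=(p_0-1)^{-1}\ge\exp(R_0^2/(16C_*))$. By the Riesz--Thorin theorem this positive operator is a contraction from $L^{1/x}$ to $L^{1/y}$ for $(x,y)$ in the triangle
$$y\le x,\qquad x\le\theta y,\qquad1-y\le\theta(1-x).$$
For $q=1/x\le\tilde q=1/y$ we have $\frac{\tilde q-1}{q-1}=\frac xy\cdot\frac{1-y}{1-x}$, and both factors are at least $1$. Hence
\begin{equation}\label{step}
\|E_AE_{A'}\|_{L^q\to L^{\tilde q}}\le1\qquad\mbox{if }\ \tilde q-1\le\theta(q-1).
\end{equation}
For $R\le2$, \eqref{hyper} follows from \eqref{step} with $R_0=R$ and H\"older's inequality.

For $R>2$ let $j$ be the integer part of $R/2$, so that $j\ge R/4$. With $\varrho=\dist(\cdot,O)$ on $\Lambda$, put $A_i=\{2i\le\varrho\le2i+1\}$ for $0\le i<j$, and $A_j=\{\varrho\ge2j\}$. The interaction is between nearest neighbours, so the fields on $A_0,\dots,A_j$ form a Markov chain, and $E_{A_0}E_{A_j}=E_{A_0}E_{A_1}\cdots E_{A_j}$. Applying \eqref{step} $j$ times with $R_0=1$ replaces $\theta$ by $\theta^j\ge e^{\gamma_1R}$. This proves \eqref{hyper}.

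For \eqref{rho}, apply \eqref{hyper} with $p=q$ to $1+\delta F$ and $1\pm\delta F'$, where $F,F'$ are bounded and centred with unit variance, and compare the terms of order $\delta^2$.\bsquare

We finally apply this to half-spaces. The measure $\nu$ inherits from the lattice the invariance under translations and under the reflection $\vartheta$ in $\{x_1=0\}$, as well as reflection positivity. Let $\cF_+=\cF_{\{x_1>0\}}$, and let $U_t$ be the translation by $t$ in the first direction. The Osterwalder--Schrader construction (cf.\ section 6.1 of [Glimm,Jaffe 87]) gives a Hilbert space $\cal K$, a contraction ${\cal J}:L^2(\cF_+;\nu)\to{\cal K}$ with dense range, and a Hamiltonian ${\bf H}\ge0$, such that
$$({\cal J}F,{\cal J}F')=\nu(\overline{\vartheta F}\,F'),\qquad e^{-t{\bf H}}{\cal J}F={\cal J}U_tF.$$

\begin{theorem}\label{T5}
Let $\chi(\nu)<\infty$ and $\gamma_2=4\tanh(\gamma_1/4)$.\\
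i)\quad $\|e^{-t{\bf H}}{\cal J}F\|\le\|F\|_{1+e^{-\gamma_2t}}$ for all $t\ge0$ and $F\in L^2(\cF_+;\nu)$.\\
ii)\quad $0$ is a simple eigenvalue of $\bf H$, and the rest of the spectrum lies in $[\gamma_1/2,\infty)$.\\
iii)\quad If $F\in L^2(\cF_+;\nu)$ is real, $\vartheta F=F$, and ${\cal J}F$ is in the domain of ${\bf H}^{1/2}$, then
$$\Ent(F^2)\le4\gamma_2^{-1}\|{\bf H}^{1/2}{\cal J}F\|^2.$$
\end{theorem}

\noindent{\bf Proof.}\quad
We have $\|e^{-t{\bf H}}{\cal J}F\|^2=\nu(\overline{\vartheta U_tF}\,U_tF)$, and the two factors belong to half-spaces at distance $2t$. For $t\ge\frac12$, \eqref{hyper} gives i) with $\gamma_1\ge\gamma_2$ in place of $\gamma_2$. For centred $F$, \eqref{rho} gives $\|e^{-t{\bf H}}{\cal J}F\|^2=O(e^{-\gamma_1t})$, and ii) follows from the spectral theorem.

On ${\rm Re}\,z=0$ the operators $e^{-z{\bf H}}{\cal J}$ are contractions from $L^2$ to $\cal K$. On ${\rm Re}\,z=\frac12$ they are contractions from $L^p$ with $p=1+e^{-\gamma_1/2}$. By Stein's interpolation theorem, for $0\le t\le\frac12$ the operator $e^{-t{\bf H}}{\cal J}$ is a contraction from $L^{p_t}$, where $1/p_t=\frac12+\frac14\gamma_2t$. As $p_t\le1+e^{-\gamma_2t}$, this completes i).

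In iii) we have $\|{\cal J}F\|=\|F\|_2$, so i) gives
$$\|F\|_2^2-\|F\|_{1+e^{-\gamma_2t}}^2\le\|{\cal J}F\|^2-\|e^{-t{\bf H}}{\cal J}F\|^2\le2t\,\|{\bf H}^{1/2}{\cal J}F\|^2.$$
Divide by $t$ and let $t\downarrow0$, as in [Gross 75]. The left derivative of $p\mapsto\|F\|_p^2$ at $p=2$ is $\frac12\Ent(F^2)$, which proves iii).\bsquare

\begin{remark}\rm
Let $g\in C_0^\infty(\R^{d-1})$, and let $\zeta_j$ be smooth probability densities on $\R$ whose supports shrink to $0$. By Lemma \ref{L7}, $\phi(\zeta_j\otimes g)$ converges in $L^2(\nu)$ to a limit that does not depend on the sequence. Functions of these time zero fields are therefore $\cF_+$-measurable and $\vartheta$-invariant. Thus iii) contains Gross's inequality for the vacuum measure of the infinite volume $\Phi^4_3$ theory.
\end{remark}

\section{Future developments}

The normalization in \eqref{form} keeps both the spectral gap and the bound \eqref{lin} uniform as $\alpha\uparrow2$. We expect the Hunt processes to converge in this limit to the stochastic quantization diffusion, up to a constant time change, but we have not proved this.

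Our constant $C_*$ grows quickly with $\chi(\nu)$, whereas Remark \ref{R2} gives only a linear lower bound. The true behaviour near the critical point is not determined here.

We have also not decided whether the coordinate forms of [AKYY 2021] are non-zero for $d=3$. The lack of quasi-invariance mentioned in the introduction suggests that their one-dimensional conditional laws may be point masses.

\section*{References}
{\small
\begin{description}\setlength{\itemsep}{0pt}
\item[{[Abouzaid et al.\ 2026]}] M. Abouzaid, A. J. Blumberg, M. Hairer et al., First Proof, arXiv:2602.05192.
\item[{[AKYY 2021]}] S. Albeverio, T. Kagawa, Y. Yahagi, M. W. Yoshida, Non-local Markovian symmetric forms on infinite dimensional spaces I, Commun. Math. Phys. 388 (2021); arXiv:2006.13571.
\item[{[AKKYY 2021]}] S. Albeverio, T. Kagawa, S. Kawasaki, Y. Yahagi, M. W. Yoshida, Non-local Markovian symmetric forms on infinite dimensional spaces, Part 2, arXiv:2105.05593.
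\item[{[Albeverio,R\"ockner 91]}] Stochastic differential equations in infinite dimensions: solutions via Dirichlet forms, Probab. Theory Relat. Fields 89 (1991).
\item[{[Albeverio,R\"udiger 2003]}] Infinite-dimensional stochastic differential equations obtained by subordination and related Dirichlet forms, J. Funct. Anal. 204 (2003).
\item[{[Bauerschmidt,Dagallier 2024]}] Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures, Comm. Pure Appl. Math. 77 (2024); arXiv:2202.02295.
\item[{[Brydges,Fr\"ohlich,Sokal 83a]}] The random-walk representation of classical spin systems and correlation inequalities II. The skeleton inequalities, Commun. Math. Phys. 91 (1983), 117--139.
\item[{[Brydges,Fr\"ohlich,Sokal 83b]}] A new proof of the existence and nontriviality of the continuum $\varphi^4_2$ and $\varphi^4_3$ quantum field theories, Commun. Math. Phys. 91 (1983), 141--186.
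\item[{[Brydges,Fr\"ohlich,Spencer 82]}] The random walk representation of classical spin systems and correlation inequalities, Commun. Math. Phys. 83 (1982).
\item[{[Caputo,Chen,Parisi 2025]}] Factorizations of relative entropy using stochastic localization, arXiv:2503.19419.
\item[{[Caputo,Parisi 2021]}] Block factorization of the relative entropy via spatial mixing, Commun. Math. Phys. 388 (2021); arXiv:2004.10574.
\item[{[Caputo,Salez 2024]}] Entropy factorization via curvature, arXiv:2407.13457.
\item[{[Carlen,Cordero-Erausquin 2009]}] Subadditivity of the entropy and its relation to Brascamp--Lieb type inequalities, Geom. Funct. Anal. 19 (2009).
\item[{[Cesi 2001]}] Quasi-factorization of the entropy and logarithmic Sobolev inequalities for Gibbs random fields, Probab. Theory Relat. Fields 120 (2001).
\item[{[Chen,Eldan 2022]}] Localization schemes: a framework for proving mixing bounds for Markov chains, arXiv:2203.04163.
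\item[{[DHYZ 2025]}] P. Duch, M. Hairer, J. Yi, W. Zhao, Ergodicity of infinite volume $\Phi^4_3$ at high temperature, arXiv:2508.07776.
\item[{[Ding,Song,Sun 2023]}] A new correlation inequality for Ising models with external fields, Probab. Theory Relat. Fields 186 (2023); arXiv:2107.09243.
\item[{[Duch,Gubinelli 2026]}] Mass gap for the fractional $\Phi^4_2$ model, arXiv:2611.17119.
\item[{[Eldan 2013]}] Thin shell implies spectral gap up to polylog via a stochastic localization scheme, Geom. Funct. Anal. 23 (2013).
\item[{[Feldman,Osterwalder 76]}] The Wightman axioms and the mass gap for weakly coupled $(\phi^4)_3$ quantum field theories, Ann. Physics 97 (1976).
\item[{[Fr\"ohlich,Simon,Spencer 76]}] Infrared bounds, phase transitions and continuous symmetry breaking, Commun. Math. Phys. 50 (1976).
\item[{[Glimm,Jaffe 87]}] Quantum Physics: A Functional Integral Point of View, 2nd ed., Springer, 1987.
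\item[{[Gross 75]}] Logarithmic Sobolev inequalities, Amer. J. Math. 97 (1975).
\item[{[Guerra,Rosen,Simon 75]}] The $P(\phi)_2$ Euclidean quantum field theory as classical statistical mechanics, Ann. of Math. 101 (1975).
\item[{[Hairer 2014]}] A theory of regularity structures, Invent. Math. 198 (2014).
\item[{[Lehec 2014]}] Short probabilistic proof of the Brascamp--Lieb and Barthe theorems, Canad. Math. Bull. 57 (2014).
\item[{[Lieb 80]}] A refinement of Simon's correlation inequality, Commun. Math. Phys. 77 (1980).
\item[{[Ma,R\"ockner 92]}] Introduction to the Theory of (Non-Symmetric) Dirichlet Forms, Springer, 1992.
\item[{[Magnen,S\'en\'eor 76]}] The infinite volume limit of the $\phi^4_3$ model, Ann. Inst. H. Poincar\'e A 24 (1976).
\item[{[Nagoji 2026]}] Maximal dissipativity for the Dirichlet operator associated to the dynamical $\Phi^4$ model on the plane, arXiv:2611.19677.
\item[{[Nelson 73]}] The free Markoff field, J. Funct. Anal. 12 (1973).
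\item[{[Rothkopf 2026]}] Jump-diffusion stochastic quantization for Euclidean lattice field theories, arXiv:2608.16451.
\item[{[Simon 80]}] Correlation inequalities and the decay of correlations in ferromagnets, Commun. Math. Phys. 77 (1980).
\item[{[Zhu,Zhu 2018]}] Dirichlet form associated with the $\Phi^4_3$ model, Electron. J. Probab. 23 (2018); arXiv:1703.09987.
\end{description}}

\end{document}
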